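\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\length}{length}

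\begin{document}

\title[Waist inequalities and lower Ricci bounds]{Waist inequalities in Riemannian manifolds with lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the codimensions in which the L\'evy--Gromov inequality extends to a waist inequality. If a closed manifold has Ricci curvature at least $K>0$, then every continuous map to $\R^2$ has a fiber whose normalized Minkowski content of codimension two is at least $K/\pi^2$. In every dimension this is $2/\pi$ times the value for the model sphere. The volume concentrates around the same fiber at the Gaussian rate, with constants independent of the dimension. In every codimension $k\geq 3$ the waist inequality fails, whatever the constant: for each $n\geq k+3$ there are $n$-manifolds with Ricci curvature at least $n-1$, and maps from them to $\R^k$, all of whose fibers have arbitrarily small normalized volume.
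\end{abstract}

\maketitle

\section{Introduction}

\subsection{Waists}

An isoperimetric inequality says that a space cannot be swept out by small hypersurfaces. A waist inequality says the same for sets of higher codimension.

Let $(M^n,g)$ be a closed connected Riemannian manifold with normalized volume $\mm$. For $Z\subset M$ set $Z^\ve:=\{x:\sfd(x,Z)<\ve\}$, and define the Minkowski content of codimension $k$ by
\[
\mm_k^+(Z):=\liminf_{\ve\downarrow0}\frac{\mm(Z^\ve)}{\omega_k\ve^k},
\]
where $\omega_k$ is the volume of the unit ball of $\R^k$. For a compact submanifold of codimension $k$ this is $|Z|/|M|$, where $|\cdot|$ denotes the volume of the appropriate dimension. The \emph{waist of codimension $k$} of $M$ is
\[
\cW_k(M):=\inf_{f\in C(M,\R^k)}\ \sup_{y\in\R^k}\ \mm_k^+\big(f^{-1}(y)\big).
\]

The basic result is Gromov's theorem \cite{GroW,Mem}: every continuous map $\Sp^n\to\R^k$ has a fiber whose $\ve$-neighborhoods have at least the volume of those of an equator $\Sp^{n-k}$. For small $\ve$ it gives $\cW_k(\Sp^n)=|\Sp^{n-k}|/|\Sp^n|$, which for regular maps goes back to Almgren's min-max theory. For large $\ve$ it shows that most of the volume lies near one fiber, a phenomenon that Gromov called concentration of maps. We refer to \cite{Guth} for a survey, to \cite{KlW} for convex bodies and to \cite{AHK} for other model spaces. Bader and Sauer \cite{BS} proved waist inequalities in codimension two which are uniform over the finite covers of a manifold with Kazhdan fundamental group.

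\subsection{Waists and Ricci curvature}

For $k=1$ the sphere is extremal among all manifolds with $\Ric\geq n-1$. Indeed the L\'evy--Gromov inequality \cite[Appendix C]{Gro}, applied at a median of $f$, gives $\cW_1(M)\geq\cW_1(\Sp^n)$. The problem studied here is whether this survives in higher codimension:

\smallskip
\begin{center}
\emph{Does $\Ric\geq n-1$ imply $\cW_k(M^n)\geq c(n,k)>0$?}
\end{center}
\smallskip

Neither of the classical methods applies. Gromov's proof cuts the sphere into convex pieces by totally geodesic hypersurfaces, which a general manifold does not have. The min-max proof relies on the tube estimate of Heintze and Karcher \cite{HK}, which for $2\leq k\leq n-1$ needs more than a Ricci bound. To our knowledge the question had no answer in either direction for $2\leq k\leq n-2$.

In codimension one there is a substitute for convex partitions. Klartag \cite{Kl} on manifolds, and Cavalletti and Mondino \cite{CM} on metric measure spaces, decompose the measure along the rays of a transport problem. The Ricci bound becomes a concavity property of the density on each ray, and the isoperimetric problem is reduced to the real line. We use this idea in one step of the proof in codimension two (Lemma \ref{lem:needle}), and show that nothing can reach codimension three.

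\subsection{Main results}

\begin{theorem}[L\'evy--Gromov in codimension two]\label{thm:two}
Let $(M^n,g)$, $n\geq2$, be a closed connected manifold with $\Ric\geq n-1$. Then
\[
\cW_2(M)\ \geq\ \frac{n-1}{\pi^2}\ =\ \frac2\pi\,\cW_2(\Sp^n).
\]
\end{theorem}

This is a special case of the next statement, which allows a weight and controls one fiber at all scales. We denote by $\Phi$ the standard Gaussian distribution function.

\begin{theorem}[Waist and concentration for maps to the plane]\label{thm:main}
Let $(M^n,g)$, $n\geq 2$, be a closed connected manifold. Let $\mm=e^{-V}\vol_g$ be a probability measure, with $V$ smooth and $\Ric+\Hess V\geq Kg$ for some $K>0$. Then for every continuous $f:M\to\R^2$ there is $y\in\R^2$ such that $Z:=f^{-1}(y)$ has the following properties:
\begin{itemize}
\item[$i)$] $\mm_2^+(Z)\geq K/\pi^2$;
\item[$ii)$] $\mm(Z^\ve)\geq\Phi(\sqrt K\,\ve-6)$ for every $\ve\geq5/\sqrt K$;
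\item[$iii)$] if $V$ is constant, then $\mm(Z^\ve)\geq c\,K\ve^2/\sqrt n$ for every $0<\ve\leq5/\sqrt K$, where $c>0$ is a universal constant.
\end{itemize}
\end{theorem}

For comparison, the $\ve$-neighborhood of $\Sp^{n-2}$ in $\Sp^n$ has measure $1-\cos^{n-1}\ve$ for $\ve\leq\pi/2$. For large $n$ this is close to $1-e^{-K\ve^2/2}$, with $K=n-1$.

From codimension three on the answer is negative.

\begin{theorem}[No waist inequality in codimension at least three]\label{thm:counter}
Let $k\geq3$ and $n\geq k+3$. For every $\tau>0$ there are a smooth metric on $M=\Sp^{k+1}\times\Sp^{n-k-1}$ with $\Ric\geq n-1$ and a Lipschitz map $f:M\to\R^k$ such that
\[
\limsup_{\ve\downarrow0}\frac{\mm\big(f^{-1}(y)^\ve\big)}{\omega_k\ve^k}\leq\tau\qquad\text{for every }y\in\R^k.
\]
In particular $\cW_k(M)\leq\tau$.
\end{theorem}

Hence, for a given $k$, the question above has a positive answer in all dimensions if and only if $k\leq2$.

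\subsection{Outline of the argument}

A fiber of codimension two separates nothing, so there are no two sides between which to transport mass. We transport $\mm$ \emph{around} the fiber instead. The argument of $f-y$ is a circle-valued function on $M\setminus f^{-1}(y)$. In Section \ref{S:balanced} we replace it by a homotopic one, $u$, which almost minimizes the total variation. The Euler--Lagrange equation provides a divergence-free field $X$ that circulates around the fiber. Its speed $q=|X|$ is essentially at most $1$, and $u$ is almost locally constant where $q<1$. A degree argument selects $y$ so that $u$ has mean zero. Balancing of this kind is familiar from two-parameter min-max for the Ginzburg--Landau energy \cite{SteGL}.

In Section \ref{S:rays} we move the measure along the geodesic rays with initial velocity $X$. As on the needles of \cite{Kl,CM}, the logarithm of the Jacobian is uniformly concave on each ray, and it starts with zero derivative. So volume is lost, and the loss has to fit inside a tube around the fiber. This bounds the tube from below in terms of $q$. The covering argument in this step is the Alexandrov--Bakelman--Pucci method, as used on manifolds in \cite{Cab,Bre}. The infinitesimal version of the step is a Bochner formula for a circle-valued map, in the spirit of \cite{SteSc}.

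It remains to exclude that $q$ is small. Since $u$ has mean zero, the set where $q$ is close to $1$ must cut $M$ into pieces of measure at most about $1/2$. In Section \ref{S:local} the localization theorem reduces the cost of such a piece to an explicit problem on the Gaussian line, whose solution gives the factor $2/\pi$.

The theorems are proved in Section \ref{S:waist}. The examples come from a time change of the sphere (see \cite{HS}), realized as a collapsed warped product as in \cite{Lott}. A time change by $e^{2u}$ multiplies volumes of codimension $k$ by $e^{-(k-2)u}$, which explains the threshold $k=2$. The possibility of shrinking a collapsed fiber along a set of codimension three also underlies the constructions of \cite{SY,HNW}.

\subsection{Future developments}

We do not find the best constant in Theorem \ref{thm:two}, and do not know whether the factor $2/\pi$ can be replaced by $1$. We also leave open whether $\sqrt n$ can be removed from Theorem \ref{thm:main}~$iii)$, and what happens for $k\geq3$ in the two dimensions $n=k+1$ and $n=k+2$. The proof uses smoothness, and it would be natural to look for a version in $\mathsf{RCD}$ spaces.

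\section{Prerequisites}

Until Section \ref{Ss:counter}, the triple $(M,g,\mm)$ and the number $K$ are as in Theorem \ref{thm:main}. We identify $\R^2$ with $\C$, and vectors with covectors.

\subsection{Weighted manifolds}

Set $\Ric_V:=\Ric+\Hess V$ and $\dv_\mm X:=\dv X-dV(X)$. Every smooth vector field satisfies
\begin{equation}\label{eq:bochner}
\dv_\mm(\nabla_XX)=X(\dv_\mm X)+\tr(\nabla X\circ\nabla X)+\Ric_V(X,X).
\end{equation}
For constant $V$ this is the Ricci identity. The general case follows from $X(XV)=\Hess V(X,X)+dV(\nabla_XX)$.

A function $\rho$ is \emph{$\lambda$-concave} if $\rho(c(t))-\lambda t^2/2$ is concave along every unit speed geodesic $c$. We will use the Riemannian convolution of Greene and Wu \cite{GW}, which averages a function over small balls. If $\rho$ is $L$-Lipschitz and $\lambda$-concave, its convolutions are smooth, have gradient of norm at most $L+o(1)$, and have Hessian at most $(\lambda+o(1))g$, as the radius tends to zero.

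\subsection{Localization}

The following is \cite[Theorem 1.2]{Kl}; see \cite[Theorem 5.1]{CM} for finite-dimensional metric measure spaces.

\begin{theorem}\label{thm:loc}
Let $b:M\to\R\setminus\{0\}$ be bounded and Borel, with $\int b\,d\mm=0$. There is a disintegration $\mm=\int_Q\mm_a\,\nu(da)$ into probability measures such that, for $\nu$-a.e.\ $a\in Q$:
\begin{itemize}
\item $\int b\,d\mm_a=0$;
\item $\mm_a$ is the image under a unit speed geodesic of a measure $e^{-\Psi_a(t)}dt$ on an interval, with $\Psi_a(t)-Kt^2/2$ convex.
\end{itemize}
\end{theorem}

One of its consequences is the Bakry--Ledoux inequality \cite{BL}: for every Borel set $B\subset M$ and every $r>0$,
\begin{equation}\label{eq:BL}
\mm(B^r)\geq\Phi\big(\Phi^{-1}(\mm(B))+\sqrt K\,r\big).
\end{equation}

\subsection{The model on the real line}\label{Ss:gauss}

Let $\gamma=\Phi'(x)\,dx$ be the standard Gaussian measure on $\R$. We need three known facts.

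\begin{itemize}
\item[(G1)] If $e^{-\Psi}dt$ is a probability measure on an interval and $\Psi(t)-t^2/2$ is convex, then it is the image of $\gamma$ under an increasing $1$-Lipschitz map \cite{Caf}.
\item[(G2)] If $w:\R\to\R$ is Lipschitz, its non-increasing rearrangement $w^*$ with respect to $\gamma$ is Lipschitz, and $\int|(w^*)'|^2d\gamma\leq\int|w'|^2d\gamma$ \cite{Ehr}.
\item[(G3)] For $v=\Phi(x)$, let $\cV(v)$ be the variance of $\gamma$ conditioned on $(-\infty,x)$, that is
\[
\cV(v)=1-\frac{\Phi'(x)}{\Phi(x)}\Big(\frac{\Phi'(x)}{\Phi(x)}+x\Big).
\]
Then $\cV$ is increasing on $(0,1)$. This is the convexity of the reciprocal of Mills' ratio \cite{Sam}.
\end{itemize}
Note that $\cV$ is continuous and $\cV(1/2)=1-2/\pi$.

\section{Balanced fibers}\label{S:balanced}

For $\delta\in(0,1]$ consider, on each cotangent space, the function
\[
F_\delta(\xi):=\sqrt{\delta^2+|\xi|^2}+\frac\delta2|\xi|^2.
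\]
Its Hessian satisfies $\delta\leq D^2F_\delta\leq2/\delta$. To a smooth $1$-form $h$ we associate the smooth field $X$ and the Lipschitz function $q$ given by
\begin{equation}\label{eq:X}
X:=DF_\delta(h)=\frac h{\sqrt{\delta^2+|h|^2}}+\delta h,\qquad q:=|X|.
\end{equation}
From the definition,
\begin{equation}\label{eq:slow}
(1-q)_+\,|h|\leq\delta,\qquad(q-1)_+\leq\delta|h|.
\end{equation}

\begin{lemma}\label{lem:kato}
On an open set where $dh=0$ we have $\tr(\nabla X\circ\nabla X)\geq0$ everywhere, and $\tr(\nabla X\circ\nabla X)\geq|\nabla q|^2$ almost everywhere.
\end{lemma}

\begin{proof}
At a given point choose an orthonormal frame with $h=|h|e_1$, and put $W:=\sqrt{\delta^2+|h|^2}$. Then $D^2F_\delta(h)$ is diagonal, with entries
\[
\lambda_1=\delta^2W^{-3}+\delta\ \leq\ \lambda_2=\dots=\lambda_n=W^{-1}+\delta.
\]
The matrix $S_{il}:=\nabla_ih_l$ is symmetric, and $\nabla_iX^l=\lambda_lS_{il}$. Therefore
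\[
\tr(\nabla X\circ\nabla X)=\sum_{i,l}\lambda_i\lambda_lS_{il}^2\geq\lambda_1^2\sum_iS_{i1}^2.
\]
Where $h\neq0$ the right-hand side equals $|\nabla q|^2$. On $\{h=0\}$ we have $\nabla q=0$ almost everywhere.
\end{proof}

\begin{lemma}\label{lem:min}
Let $\alpha$ be a smooth $1$-form on $M$ with $|\alpha|\leq A$. The functional $\varphi\mapsto\int F_\delta(\alpha+d\varphi)\,d\mm$ has a unique minimizer $\varphi\in W^{1,2}(M)$ with mean zero. It is smooth, and the map $\alpha\mapsto\varphi$ is continuous from $L^2$ to $W^{1,2}$. For $h:=\alpha+d\varphi$ we have
\[
\dv_\mm X=0,\qquad\int(q-1)_+^2\,d\mm\leq C\delta,\qquad\osc\varphi\leq C,
\]
where $C$ depends on $(M,g,\mm)$ and $A$, but not on $\delta$.
\end{lemma}

\begin{proof}
Existence and uniqueness follow from uniform convexity, and $\dv_\mm X=0$ is the Euler--Lagrange equation. The integrand is smooth, uniformly convex and of quadratic growth, so $\varphi$ is smooth by the De Giorgi--Nash and Schauder theories \cite[Chapters 4 and 5]{LU}. If $\alpha'$ is another form, the two equations give
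\[
\delta\|h-h'\|_2^2\leq\int\langle X-X',h-h'\rangle\,d\mm=\int\langle X-X',\alpha-\alpha'\rangle\,d\mm\leq\frac2\delta\|h-h'\|_2\|\alpha-\alpha'\|_2.
\]
Together with the Poincar\'e inequality, this proves continuity. By \eqref{eq:slow} and minimality,
\[
\int(q-1)_+^2\,d\mm\leq2\delta\int F_\delta(h)\,d\mm\leq2\delta\int F_\delta(\alpha)\,d\mm\leq C\delta.
\]

To bound the oscillation, let $t$ be at most a median of $\varphi$. Set $\mu(t):=\mm(\{\varphi<t\})\leq1/2$ and $U(t):=\int(t-\varphi)_+\,d\mm$, so that $U'=\mu$ almost everywhere. Comparing $\varphi$ with $\max(\varphi,t)$ and using $F_\delta(\xi)\geq|\xi|$, we get $\int_{\{\varphi<t\}}|d\varphi|\,d\mm\leq C\mu(t)$. The Sobolev--Poincar\'e inequality in $W^{1,1}(M)$ and H\"older's inequality then give $U\leq C\mu^{1+1/n}$. Hence $U\leq C$, and $(U^{1/(n+1)})'\geq1/C$ for a.e.\ such $t>\min\varphi$. It follows that $\min\varphi$ is within $C$ of the median. The same argument applies to $\max\varphi$.
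\end{proof}

We can now select the fiber.

\begin{theorem}\label{thm:balanced}
Let $f:M\to\C$ be continuous. There exist a point $y\in\C$, numbers $\delta_j\in(0,1]$ and $C_j\geq1$ with $\delta_jC_j\to0$, open sets $\Omega_j\subset M$, smooth $1$-forms $h_j$ on $M$ and smooth maps $u_j:M\to\{|\zeta|\leq1\}\subset\C$ with the following properties. Let $Z:=f^{-1}(y)$, and let $X_j,q_j$ be given by \eqref{eq:X} with $h=h_j$ and $\delta=\delta_j$. Then:
\begin{enumerate}
\item each compact subset of $M\setminus Z$ is contained in $\Omega_j$ for all large $j$;
\item on $\Omega_j$ we have $dh_j=0$, $|u_j|=1$ and $du_j=iu_jh_j$;
\item $\dv_\mm X_j=0$ on $M$, and $\int u_j\,d\mm=0$;
\item $(q_j-1)_+\to0$ in $L^2(\mm)$, and $|\int_ch_j|\leq C_j(1+\length(c))$ for every rectifiable curve $c$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take smooth maps $f_j\to f$ uniformly, and $R>2$ with $|f_j|\leq R/2$ for all $j$. Let $\chi_j:\C\to[0,1]$ be smooth, equal to $0$ near the origin and to $1$ on $\{|\zeta|\geq1/j\}$. Let $d\theta$ be the angular form on $\C\setminus\{0\}$. For $|y|\leq R$ put
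\[
\alpha_{j,y}:=(f_j-y)^*(\chi_j\,d\theta).
\]
For fixed $j$ these forms are bounded uniformly in $y$. Let $C_j\geq1$ exceed both this bound and the corresponding constant of Lemma \ref{lem:min}, and set $\delta_j:=1/(jC_j)$. Let $\varphi_{j,y}$ be the minimizer for $\alpha_{j,y}$ and $\delta_j$, and define
\[
u_{j,y}:=e^{i\varphi_{j,y}}\,\chi_j(f_j-y)\,\frac{f_j-y}{|f_j-y|},\qquad G_j(y):=\int u_{j,y}\,d\mm.
\]
By Lemma \ref{lem:min}, $G_j$ is continuous on the disc $\{|y|\leq R\}$.

Suppose $|y|=R$. Then $\chi_j(f_j-y)\equiv1$ and $\alpha_{j,y}=d\theta_y$, where $\theta_y:=\arg(1-f_j/y)$ takes values in $(-\pi/2,\pi/2)$. Since $F_\delta$ is smallest at $0$, the minimizer is $\bar\theta_y-\theta_y$, with $\bar\theta_y:=\int\theta_y\,d\mm$. Thus $G_j(y)=-e^{i\bar\theta_y}y/|y|$. This map has degree one on the boundary circle, so $G_j$ vanishes at some point $y_j$ of the disc.

Passing to a subsequence, assume $y_j\to y$. Set
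\[
h_j:=\alpha_{j,y_j}+d\varphi_{j,y_j},\qquad u_j:=u_{j,y_j},\qquad\Omega_j:=\{|f_j-y_j|>1/j\}.
\]
Property (1) holds because $f_j-y_j\to f-y$ uniformly. The others follow from the construction and Lemma \ref{lem:min}.
\end{proof}

From now on $f$ is the map in Theorem \ref{thm:main}, and we fix the objects provided by Theorem \ref{thm:balanced}.

\section{Transport rays and curved Jacobians}\label{S:rays}

For $\ve>0$ let $A_j^\pm(\ve)$ be the Borel set of points $x$ such that the closed ball $\bar B(x,\ve/2)$ lies in $\Omega_j$ and
\[
\pm\int_ch_j\geq-\delta_j\ve\qquad\text{for every geodesic $c$ starting at $x$ with }\length(c)\leq\ve/2.
\]
These are the points at which the phase of $u_j$ almost has a minimum, respectively a maximum, on a ball of radius $\ve/2$. The next proposition says that most points are of both kinds, unless the tube around $Z$ is large.

\begin{proposition}\label{prop:rays}
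Let $0<\ve<\ve'$. For all large $j$ and for both signs,
\[
\big(1-e^{-K\ve^2/8}\big)\,\mm\big(M\setminus A_j^\pm(\ve)\big)\leq\mm(Z^{\ve'}).
\]
\end{proposition}

\begin{proof}
We treat the sign $+$; for the other, replace $(h_j,X_j)$ by $(-h_j,-X_j)$. Fix $\ell\in(\ve,\ve')$. For large $j$ we have $\bar B(z,\ell)\subset\Omega_j$ for every $z\notin Z^{\ve'}$. We drop the index $j$ from $h_j$, $X_j$, $q_j$ and $\delta_j$. Let $T_t(x):=\exp_x(tX(x))$, and let $J_t(x)$ be the Jacobian of $T_t$ with respect to $\mm$.

\medskip
{\bf Step 1.} \emph{Every point outside the tube is reached by a minimizing ray.}

Let $L$ be the Legendre transform of $F_\delta$. It is smooth, radial and uniformly convex. Since $|\xi|\leq F_\delta(\xi)\leq\delta+|\xi|+\delta|\xi|^2/2$, we have
\begin{equation}\label{eq:L}
L(v)\leq0\quad\text{if }|v|\leq1,\qquad L(v)\geq\frac{(|v|-1)_+^2}{2\delta}-\delta\quad\text{for all }v.
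\end{equation}
Given $z\notin Z^{\ve'}$, minimize
\[
\cA(c):=\int_0^\ve L(\dot c)\,dt-\int_ch
\]
among Lipschitz curves $c:[0,\ve]\to M$ with $c(\ve)=z$ and $\length(c)\leq\ell$. By Jensen's inequality it suffices to consider curves of constant speed. These form a compact family, on which the first term is lower semicontinuous. The second term is continuous, because $h$ is closed near $\bar B(z,\ell)$. So a minimizer $c$ exists.

The constant curve has $\cA\leq0$. By \eqref{eq:L} and Theorem \ref{thm:balanced}(4), a curve of length $\ell$ has
\[
\cA\geq\frac{(\ell-\ve)^2}{2\ve\delta_j}-\ve\delta_j-C_j(1+\ell),
\]
which is positive for large $j$ because $\delta_jC_j\to0$. Hence $\length(c)<\ell$, and $c$ is an unconstrained local minimizer with free initial point $x:=c(0)$.

The Euler--Lagrange equation of $L$ says that $DL(\dot c)$ is parallel along $c$, so $c$ is a geodesic. The transversality condition is $DL(\dot c(0))=h(x)$, that is $\dot c(0)=X(x)$. Therefore $c(t)=T_t(x)$. By Jacobi's necessary condition there is no focal point before time $\ve$, which means that $dT_t(x)$ is invertible for $0\leq t<\ve$.

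\medskip
{\bf Step 2.} \emph{The Jacobian along the ray.}

Let $0\leq t<\ve$. Near $(t,c(t))$, the geodesics $T_\cdot(x')$ with $x'$ close to $x$ have a smooth velocity field $b_t$, which satisfies $\partial_tb+\nabla_bb=0$. These geodesics are the projections of the orbits of the Hamiltonian flow of $F_\delta$ that start on the graph of $h$. That graph is Lagrangian, and so are its images under the flow. Thus $b_t=DF_\delta(h_t)$ for a closed local $1$-form $h_t$, and $\tr(\nabla b_t\circ\nabla b_t)\geq0$ by Lemma \ref{lem:kato}. Since $\frac d{dt}\log J_t(x)=\dv_\mm b_t(c(t))$, formula \eqref{eq:bochner} gives
\[
\frac{d^2}{dt^2}\log J_t(x)=-\tr(\nabla b_t\circ\nabla b_t)-\Ric_V(\dot c,\dot c)\leq-Kq(x)^2.
\]
At $t=0$ both $\log J_t$ and its derivative $\dv_\mm X$ vanish. Letting $t\uparrow\ve$ we conclude that
\begin{equation}\label{eq:jac}
0\leq J_\ve(x)\leq e^{-K\ve^2q(x)^2/2}.
\end{equation}

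\medskip
{\bf Step 3.} \emph{Slow rays start in $A_j^+(\ve)$.}

Suppose $q(x)\leq1/2$. Then $\length(c)\leq\ve/2$, so $\bar B(x,\ve/2)\subset\bar B(z,\ell)\subset\Omega_j$. Let $c'$ be a geodesic from $x$ of length at most $\ve/2$. Follow $c'$ backwards and then $c$, at constant speed. This is a competitor of speed at most $1$, so by \eqref{eq:L}
\[
-\delta\ve-\int_ch\ \leq\ \cA(c)\ \leq\ \int_{c'}h-\int_ch.
\]
Hence $x\in A_j^+(\ve)$.

Let $S$ be the Borel set of all points that satisfy \eqref{eq:jac} and belong to $A_j^+(\ve)\cup\{q>1/2\}$. We have shown that $T_\ve(S)\supset M\setminus Z^{\ve'}$. By the area formula,
\[
1-\mm(Z^{\ve'})\leq\int_SJ_\ve\,d\mm\leq\mm(A_j^+(\ve))+e^{-K\ve^2/8}\,\mm(M\setminus A_j^+(\ve)),
\]
which is the claim.
\end{proof}

For small tubes we also need the term $\tr(\nabla X\circ\nabla X)$, which was discarded in Step 2. For $\rho\in C^\infty(M)$ let $\Lambda_\rho$ be the positive part of the largest eigenvalue of $\Hess\rho$, and put
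\[
\cH(\rho):=\int\Lambda_\rho\,d\mm.
\]
This functional is convex.

\begin{proposition}\label{prop:inf}
If $\rho:M\to[0,1]$ is smooth and vanishes near $Z$, then
\[
\limsup_{j\to\infty}\int\rho\,\big(Kq_j^2+|\nabla q_j|^2\big)\,d\mm\leq\cH(\rho).
\]
\end{proposition}

\begin{proof}
For large $j$ we have $\supp\rho\subset\Omega_j$. Write $X=X_j$. By Lemma \ref{lem:kato}, formula \eqref{eq:bochner} and $\dv_\mm X=0$, the integral on the left is at most
\[
\int\rho\,\dv_\mm(\nabla_XX)\,d\mm=-\int d\rho(\nabla_XX)\,d\mm=\int\big(\Hess\rho(X,X)-X(X\rho)\big)\,d\mm.
\]
The term $X(X\rho)$ integrates to zero, and the other term gives at most $\int\Lambda_\rho\,q_j^2\,d\mm$. Since $\Lambda_\rho$ is bounded and $(q_j-1)_+\to0$ in $L^2$, the claim follows.
\end{proof}

\section{Localization and almost constant phases}\label{S:local}

For a Lipschitz function $w:M\to[0,1]$ set
\[
\cE(w):=\int\big(K(1-w)^2+|\nabla w|^2\big)\,d\mm.
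\]
We first bound $\cE(w)$ from below when $w$ has small support. This is a comparison of Talenti's type \cite{Tal}, which we obtain by localization.

\begin{lemma}\label{lem:needle}
Let $w:M\to[0,1]$ be Lipschitz, with $v:=\mm(\{w>0\})\in(0,1)$. Then
\[
K-\cE(w)=\int\big(K(2w-w^2)-|\nabla w|^2\big)\,d\mm\leq K\,v\,\cV(v).
\]
\end{lemma}

\begin{proof}
By scaling assume $K=1$.

\medskip
{\bf Step 1.} \emph{Reduction to the line.}

Apply Theorem \ref{thm:loc} to $b=\mathbf 1_{\{w>0\}}-v$. On almost every needle, $\mm_a(\{w>0\})=v$, and the derivative of $w$ along the needle is bounded in modulus by $|\nabla w|$, $\mm_a$-almost everywhere. It is therefore enough to prove the inequality on a needle. By (G1) we may replace the needle by $(\R,\gamma)$, and by (G2) we may assume that $w$ is non-increasing. Then $w=0$ on $[x_0,\infty)$, where $\Phi(x_0)=v$.

\medskip
{\bf Step 2.} \emph{The Gaussian half-line.}

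Let $z:=1-w$ and $p(x):=x+\Phi'(x)/\Phi(x)$. A direct computation gives $(p\,\Phi')'=(1-p^2)\Phi'$. Hence
\[
(z^2p\,\Phi')'=\big(2zz'p+z^2-z^2p^2\big)\Phi'\leq\big(z^2+|z'|^2\big)\Phi'.
\]
We have $z(x_0)=1$, and $p\,\Phi'\to0$ at $-\infty$. Integrating over $(-\infty,x_0)$ we obtain
\[
\int_\R\big(2w-w^2-|w'|^2\big)\,d\gamma=v-\int_{-\infty}^{x_0}\big(z^2+|z'|^2\big)\,d\gamma\leq v-p(x_0)\Phi'(x_0)=v\,\cV(v).\qedhere
\]
\end{proof}

The functions to which we apply this do not have small support. However, their support splits into pieces according to the value of the phase.

\begin{proposition}\label{prop:phase}
Let $w_j:M\to[0,1]$ be Lipschitz and let $u_j:M\to\{|\zeta|\leq1\}$ be smooth. Assume that $|u_j|=1$ on $\{w_j>0\}$, that $\int u_j\,d\mm=0$, and that $w_j|du_j|\leq\delta_j\to0$. Then
\[
\liminf_{j\to\infty}\cE(w_j)\geq\frac{2K}\pi.
\]
\end{proposition}

\begin{proof}
We may assume that $\cE(w_j)$ is bounded, and we omit the index $j$. Fix $\beta\in(0,1)$ and a smooth $\psi:[-1,1]\to[0,1]$ with $\psi=0$ on $[-1,\cos\beta]$ and $\psi=1$ on $[\cos(\beta-\beta^2),1]$. For $t\in[0,2\pi]$ put
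\[
\psi_t:=\psi\big(\operatorname{Re}(e^{-it}u)\big),\qquad w_t:=\psi_t\,w,\qquad E_t:=\{w>0,\ \operatorname{Re}(e^{-it}u)>\cos\beta\}.
\]
The function $\operatorname{Re}(e^{-it}u)$ has mean zero and is at least $-1$. Hence $\mm(E_t)\leq v_\beta:=1/(1+\cos\beta)<1$. Since $\{w_t>0\}\subset E_t$, Lemma \ref{lem:needle} and (G3) give
\begin{equation}\label{eq:piece}
\int\big(K(2w_t-w_t^2)-|\nabla w_t|^2\big)\,d\mm\leq K\,\cV(v_\beta)\,\mm(E_t),
\end{equation}
the case $w_t\equiv0$ being trivial. Moreover $|\nabla w_t|\leq\psi_t|\nabla w|+\|\psi'\|_\infty\delta$.

Now average \eqref{eq:piece} over $t$. At a point where $w>0$, the average of $\mathbf 1_{E_t}$ is $\beta/\pi$, that of $\psi_t^2$ is at most $\beta/\pi$, and that of $\psi_t$ is at least $(1-\beta)\beta/\pi$. On $\{w=0\}$ the integrands vanish almost everywhere. Dividing by $\beta/\pi$ we get
\[
\int\big(2K(1-\beta)w-Kw^2-|\nabla w|^2\big)\,d\mm\leq K\,\cV(v_\beta)+o(1)\qquad\text{as }j\to\infty.
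\]
The left-hand side is at least $K-\cE(w)-2K\beta$. Thus $\liminf_j\cE(w_j)\geq K(1-\cV(v_\beta)-2\beta)$. As $\beta\downarrow0$ this tends to $K(1-\cV(1/2))=2K/\pi$.
\end{proof}

Combining the two sections, we find that cutting off the fiber has a definite cost.

\begin{theorem}\label{thm:cutoff}
If $\rho:M\to[0,1]$ is smooth and vanishes near $Z$, then
\[
\sqrt{\cH(\rho)}+\sqrt{\cE(\rho)}\geq\sqrt{2K/\pi}.
\]
\end{theorem}

\begin{proof}
Let $\bar q_j:=\min(q_j,1)$ and $w_j:=\rho\,(1-\bar q_j)$. By Theorem \ref{thm:balanced} and \eqref{eq:slow}, the pairs $(w_j,u_j)$ satisfy the assumptions of Proposition \ref{prop:phase} for large $j$. We have
\[
1-w_j=(1-\rho)+\rho\,\bar q_j,\qquad\nabla w_j=(1-\bar q_j)\nabla\rho-\rho\,\nabla\bar q_j.
\]
The triangle inequality in $L^2$ and $\rho^2\leq\rho$ give
\[
\sqrt{\cE(w_j)}\leq\sqrt{\cE(\rho)}+\Big(\int\rho\,\big(Kq_j^2+|\nabla q_j|^2\big)\,d\mm\Big)^{1/2}.
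\]
The claim follows from Propositions \ref{prop:inf} and \ref{prop:phase}.
\end{proof}

\section{Waist inequalities and their failure}\label{S:waist}

\subsection{Lower bound for the Minkowski content}

\begin{proof}[Proof of Theorem \ref{thm:main} $i)$ and of Theorem \ref{thm:two}]
The set $Z$ is not empty, since otherwise $\rho\equiv1$ would contradict Theorem \ref{thm:cutoff}. We may assume that $\mu:=\mm_2^+(Z)$ is finite. Fix $\eta\in(0,1/10)$.

\medskip
{\bf Step 1.} \emph{Cut-off functions at one scale.}

Let $B(r):=\min\{1,(r-\eta)_+^2/(1-2\eta)^2\}$. Since $M$ is compact, $r=\sfd(z,\cdot)$ satisfies $\Hess r\leq(r^{-1}+Cr)(g-dr^2)$ for small $r>0$, uniformly in $z$. So for small $\ve$ each function $B(\sfd(z,\cdot)/\ve)$ is $\lambda$-concave, with
\[
\lambda=\frac{2+O(\ve^2)}{(1-2\eta)^2\ve^2}.
\]
The same holds for their infimum over $z\in Z$, which is $B(\sfd(\cdot,Z)/\ve)$. This function vanishes on $Z^{\eta\ve}$ and equals $1$ outside $Z^{(1-\eta)\ve}$. By convolution we obtain, for all small $\ve$, a smooth $\rho_\ve:M\to[0,1]$ which vanishes near $Z$, has $\supp(1-\rho_\ve)\subset Z^\ve$, and satisfies
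\[
|\nabla\rho_\ve|\leq\frac3\ve,\qquad\Hess\rho_\ve\leq\frac{2(1+\eta)}{(1-2\eta)^2\ve^2}\,g.
\]

\medskip
{\bf Step 2.} \emph{Averaging over scales.}

Given $N$, choose small radii $\ve_1>\dots>\ve_N$ with $\mm(Z^{\ve_i})\leq\pi\ve_i^2(\mu+\eta)$ and $\rho_{\ve_i}=0$ on $Z^{\ve_{i+1}}$. Let $\rho:=\frac1N\sum_i\rho_{\ve_i}$. By convexity,
\[
\cH(\rho)\leq\frac{1+\eta}{(1-2\eta)^2}\,2\pi(\mu+\eta).
\]
At each point at most one of the gradients $\nabla\rho_{\ve_i}$ is nonzero. Therefore
\[
\cE(\rho)\leq\pi(\mu+\eta)\Big(K\ve_1^2+\frac9N\Big).
\]
Apply Theorem \ref{thm:cutoff}. Let $N\to\infty$ and $\ve_1\to0$, and then $\eta\to0$. We obtain $2\pi\mu\geq2K/\pi$, which is $i)$.

Theorem \ref{thm:two} is the case of constant $V$ and $K=n-1$, since $|\Sp^{n-2}|/|\Sp^n|=(n-1)/(2\pi)$.
\end{proof}

\subsection{Lower bounds for the tubes}

\begin{proof}[Proof of Theorem \ref{thm:main} $ii)$]
Take $\ve=4/\sqrt K$ and $\ve'=5/\sqrt K$, and let $A_j:=A_j^+(\ve)\cap A_j^-(\ve)$. By Proposition \ref{prop:rays}, for large $j$,
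\begin{equation}\label{eq:Aj}
(1-e^{-2})\big(1-\mm(A_j)\big)\leq2\,\mm(Z^{\ve'}).
\end{equation}
By Theorem \ref{thm:balanced}(2), if $x\in A_j$ and $\sfd(x,x')\leq\ve/2$, then $|u_j(x)|=1$ and $|u_j(x')-u_j(x)|\leq\delta_j\ve$.

Let $a_j$ and $b_j$ be medians of $\operatorname{Re}u_j$ and $\operatorname{Im}u_j$. Each of the four sets
\[
\{\operatorname{Re}u_j\leq a_j\},\quad\{\operatorname{Re}u_j\geq a_j\},\quad\{\operatorname{Im}u_j\leq b_j\},\quad\{\operatorname{Im}u_j\geq b_j\}
\]
has measure at least $1/2$. By \eqref{eq:BL}, its $\ve/2$-neighborhood has measure at least $\Phi(2)$. Let $A_j'$ be the intersection of $A_j$ with these four neighborhoods. On $A_j'$ the map $u_j$ has modulus one and is within $2\delta_j\ve$ of the constant $a_j+ib_j$. Since $\int u_j\,d\mm=0$ and $|u_j|\leq1$, this forces $\mm(A_j')\leq1/2+o(1)$. Hence, for large $j$,
\[
\mm(A_j)\leq\tfrac12+4\Phi(-2)+o(1)<0.6.
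\]
Now \eqref{eq:Aj} gives $\mm(Z^{\ve'})\geq0.2\,(1-e^{-2})>0.17>\Phi(-1)$. Applying \eqref{eq:BL} to $Z^{\ve'}$, we get $\mm(Z^r)\geq\Phi(\sqrt K\,r-6)$ for every $r\geq\ve'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} $iii)$]
Here $C$ denotes universal constants. Let $P_t=e^{t\Delta}$ be the heat semigroup. Since $\Ric\geq0$, it does not increase Lipschitz constants. Moreover the Laplacian comparison $\Delta\sfd^2(x,\cdot)\leq2n$ gives $P_t(\sfd^2(x,\cdot))(x)\leq2nt$.

Let $\psi:=(1-\sfd(\cdot,Z)/\ve)_+$ and $t:=\ve^2/(32n)$. Then $|\nabla P_t\psi|\leq1/\ve$ and $|P_t\psi-\psi|\leq\sqrt{2nt}/\ve=1/4$. By the integrated Bochner formula and the spectral theorem,
\[
\int|\Hess P_t\psi|^2\,d\mm\leq\int(\Delta P_t\psi)^2\,d\mm\leq\frac1{2et}\int|\nabla\psi|^2\,d\mm\leq\frac{Cn}{\ve^4}\,\mm(Z^\ve).
\]
Fix a smooth $B:\R\to[0,1]$ with $B=1$ on $(-\infty,1/4]$ and $B=0$ on $[1/2,\infty)$, and let $\rho:=B(P_t\psi)$. Then $\rho$ vanishes near $Z$. Outside $Z^\ve$ it equals $1$ and its derivatives vanish. By the chain rule, the Cauchy--Schwarz inequality on $Z^\ve$, and $K\leq25/\ve^2$,
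\[
\cH(\rho)\leq\frac{C\sqrt n}{\ve^2}\,\mm(Z^\ve),\qquad\cE(\rho)\leq\frac C{\ve^2}\,\mm(Z^\ve).
\]
Theorem \ref{thm:cutoff} gives the claim.
\end{proof}

\subsection{Failure in codimension at least three}\label{Ss:counter}

Let $k\geq3$ and $p:=n-k-1\geq2$. We denote by $g_0$ the round metric of $\Sp^{k+1}$. Differential operators without a subscript refer to $g_0$.

\begin{lemma}\label{lem:u}
Let $\Gamma\subset\Sp^{k+1}$ be a finite union of disjoint circles, and let $A\geq2$ and $\Lambda>0$. There is a smooth $u:\Sp^{k+1}\to[0,\infty)$ with $u>\Lambda$ on $\Gamma$ and
\[
-\Delta u-A|\nabla u|^2\geq e^{2u}-2\qquad\text{on }\Sp^{k+1}.
\]
\end{lemma}

\begin{proof}
Let $\psi$ be smooth, positive outside $\Gamma$, and equal to $\sfd^2(\cdot,\Gamma)$ near $\Gamma$. Since $\Gamma$ has codimension $k$, we have $\Delta\psi=2k\geq6$ on $\Gamma$. So $\Delta\psi\geq11/2$ and $|\nabla\psi|^2=4\psi$ on a neighborhood of $\Gamma$. For $\theta\in(0,1]$ let $U:=(\psi+\theta)^{-1/4}$. On that neighborhood,
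\[
-\Delta U=\tfrac14U^5\Delta\psi-\tfrac5{16}U^9|\nabla\psi|^2\geq\big(\tfrac{11}8-\tfrac54\big)U^5=\tfrac18U^5.
\]
Hence $-\Delta U\geq U^5/8-C_0$ on the whole sphere, with $C_0>0$ independent of $\theta$.

Fix $\lambda>0$ with $\lambda C_0\leq1/2$ and $192A\lambda^4\leq1$. Put $T:=\lambda U$ and $u:=A^{-1}\log(1+T)$. Then
\[
-\Delta u-A|\nabla u|^2=\frac{-\lambda\Delta U}{A(1+T)}\geq\frac{24\,T^5}{1+T}-\frac12\geq T-1.
\]
The last inequality is clear for $T\leq1/2$. For $T\geq1/2$ it follows from $24T^5/(1+T)\geq8T^4\geq T$. Since $e^{2u}\leq1+T$, the differential inequality holds for every $\theta$. Finally $u>\Lambda$ on $\Gamma$ if $\theta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
It is enough to achieve $\Ric\geq1$, since the final rescaling multiplies all contents by $(n-1)^{k/2}$. Write the points of $\Sp^{k+1}$ as $(x,t,z)\in\R^k\times\R\times\R$. Fix $\Lambda>0$ and $s\in(0,1/2)$ with $s^{-2}$ irrational. No point of $s\Z^k$ has norm one, so
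\[
\Gamma:=\{(x,t,z)\in\Sp^{k+1}:x\in s\Z^k\}
\]
is a finite union of disjoint circles. Let $u$ be given by Lemma \ref{lem:u} with $A:=(k-1)+(k-1)^2/p$.

\medskip
{\bf Step 1.} \emph{The metric.}

Let $\tilde g:=e^{2u}g_0$ and $w:=e^{-(k-1)u/p}$. For $\kappa>0$ consider on $M=\Sp^{k+1}\times\Sp^p$ the warped product
\[
g:=\tilde g+\kappa^2w^2g_{\Sp^p}.
\]
We use the standard formulas \cite[1.159 and 9.106]{Bes}. The mixed components of $\Ric_g$ vanish. On a unit vector tangent to $\Sp^p$, the value of $\Ric_g$ is
\[
\frac{p-1}{\kappa^2w^2}-\frac{\Delta_{\tilde g}w}w-(p-1)\frac{|dw|^2_{\tilde g}}{w^2},
\]
and we fix $\kappa$ so small that this is at least $1$ everywhere. For the horizontal directions we have
\begin{align*}
\Ric_{\tilde g}&=k\,g_0-(k-1)(\Hess u-du\otimes du)-\big(\Delta u+(k-1)|\nabla u|^2\big)g_0,\\
\Hess_{\tilde g}u&=\Hess u-2\,du\otimes du+|\nabla u|^2g_0.
\end{align*}
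Therefore the horizontal part of $\Ric_g$ is
\begin{align*}
\Ric_{\tilde g}-p\,\frac{\Hess_{\tilde g}w}w
&=\Ric_{\tilde g}+(k-1)\Hess_{\tilde g}u-\frac{(k-1)^2}p\,du\otimes du\\
&=(k-\Delta u)\,g_0-A\,du\otimes du\ \geq\ (k-2+e^{2u})\,g_0\ \geq\ \tilde g.
\end{align*}
Thus $\Ric_g\geq g$.

Since $u\geq0$, the total volume satisfies
\[
|M|=\kappa^p|\Sp^p|\int e^{2u}\,d\vol_{g_0}\geq\kappa^p|\Sp^p|\,|\Sp^{k+1}|.
\]
So for every compact smooth arc $\sigma\subset\Sp^{k+1}$,
\begin{equation}\label{eq:arc}
\frac{|\sigma\times\Sp^p|}{|M|}\leq\frac1{|\Sp^{k+1}|}\int_\sigma e^{-(k-2)u}\,d\ell,
\end{equation}
where $d\ell$ is the length element of $g_0$.

\medskip
{\bf Step 2.} \emph{The map.}

By compactness we can choose $\eta\in(0,s)$ so small that $u>\Lambda$ at every point of $\Sp^{k+1}$ with $\operatorname{dist}(x,s\Z^k)\leq\sqrt k\,s\eta$. Let $H:\R\to\R$ be the increasing homeomorphism which is affine on $[0,1-\eta]$ and on $[1-\eta,1]$, and satisfies
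\[
H(0)=0,\qquad H(1-\eta)=\eta,\qquad H(r+1)=H(r)+1.
\]
Define a Lipschitz map $f=(f_1,\dots,f_k):M\to\R^k$, independent of the point of $\Sp^p$, by
\[
f_i(x,t,z):=H^{-1}(x_i/s)-t.
\]
Then $f^{-1}(y)=\Sigma_y\times\Sp^p$, where $\Sigma_y$ is described by
\[
t\in[-1,1],\qquad x_i=x_i(t):=sH(y_i+t),\qquad z^2=1-t^2-|x(t)|^2.
\]

\medskip
{\bf Step 3.} \emph{The fibers.}

Fix $y$. The values of $t$ at which some $y_i+t$ lies in $\Z\cup(\Z-\eta)$ divide $[-1,1]$ into at most $6k+1$ intervals, and $x(t)$ is affine on each of them. The part of $\Sigma_y$ over such an interval $I$ lies in an affine $2$-plane which is invariant under $z\mapsto-z$. So it consists of two branches $\{\pm z\geq0\}$. Each branch is empty, a point, or a circular arc contained in a half-circle. There are two cases.

\begin{itemize}
\item On $I$, every $y_i+t$ lies in $\Z+[0,1-\eta]$. Then $u>\Lambda$ on both branches, and each has length at most $\pi$.
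\item On $I$, some $y_i+t$ lies in $\Z+[1-\eta,1]$. Then $I$ has length at most $\eta\leq s$, and every coordinate of $x$ varies by at most $s$ on $I$. Hence $z^2$ varies by at most $4\sqrt k\,s$ along a branch. So each branch has diameter, and therefore length, at most $C(k)\sqrt s$.
\end{itemize}

Thus $f^{-1}(y)$ is a finite union of compact submanifolds $\sigma\times\Sp^p$, possibly with boundary, of codimension at least $k$. For each of them $\mm((\sigma\times\Sp^p)^\ve)/(\omega_k\ve^k)$ converges to the normalized $(n-k)$-volume. Summing \eqref{eq:arc} over the branches, and using $u\geq0$ and $k\geq3$, we find
\[
\limsup_{\ve\downarrow0}\frac{\mm\big(f^{-1}(y)^\ve\big)}{\omega_k\ve^k}\leq C(k)\big(e^{-\Lambda}+\sqrt s\big)\qquad\text{for every }y\in\R^k.
\]
The right-hand side is arbitrarily small when $\Lambda$ is large and $s$ is small.
\end{proof}

\end{document}
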